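\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{coralph}[mainthm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\wX}{\widetilde X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\WF}{WF}
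\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[Holomorphic Anosov diffeomorphisms]{Holomorphic Anosov diffeomorphisms with constant periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a holomorphic Anosov diffeomorphism of a compact complex manifold is biholomorphically conjugate to an affine automorphism of a complex infra-nilmanifold if and only if, up to a finite cover and an iterate, it has constant periodic data. Nothing is assumed about the topology of the manifold, the existence of a K\"ahler metric, transitivity, or the regularity of the invariant distributions. Ghys' conjecture is therefore equivalent to a statement about the multipliers of periodic orbits. On infra-nilmanifolds, we deduce the conjecture when the Hodge numbers of the finite covers are bounded. We also prove it there when the invariant distributions are holomorphic, which answers a question of Zhang.

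The main tool is a triangularization theorem for smooth and holomorphic cocycles with constant periodic data, valid without any bunching condition. It is proved by viewing Ruelle resonant states as a module whose character can be read off from periodic orbits.
\end{abstract}

\maketitle

\section{Introduction}
Smooth Anosov diffeomorphisms are flexible: the eigenvalues at a periodic orbit can be changed by a local perturbation. Holomorphic ones admit no local perturbations, and Ghys \cite{ghy95} conjectured that they are all algebraic. Let us call a holomorphic diffeomorphism \emph{affine} if it is biholomorphically conjugate to an affine automorphism of a complex infra-nilmanifold (see Section~\ref{sec nil}). All manifolds in this paper are connected.

\begin{problem}[Ghys]\label{problem}
Let $f$ be a holomorphic Anosov diffeomorphism of a compact complex manifold $X$. Show that $f$ is affine.
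\end{problem}

The problem has a topological part, which is to show that $X$ is an infra-nilmanifold, and an analytic part, which is to identify the complex structure. Ghys \cite{ghy95} solved it for surfaces. Cantat \cite{can04} solved it for projective manifolds, when the stable and unstable distributions are holomorphic or one of them has complex dimension one. Zhang \cite{zha26b} recently settled the codimension-one case on arbitrary compact complex manifolds, and the case of holomorphic distributions on manifolds homeomorphic to tori. In higher codimension, the distributions need not be holomorphic even for affine maps \cite{zha26b}. The result known in this generality is that $f$ is affine if it is bi-Lipschitz conjugate to an affine map of a real infra-nilmanifold \cite{zha26a}. There the algebraic model is given in advance.

In this paper, we construct the model from the multipliers of periodic orbits alone. This solves both parts of Problem~\ref{problem} under a condition that is also necessary. We do not prove that the condition always holds, so the full conjecture remains open.

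\subsection{Cocycles and periodic data}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of a closed manifold $M$. A \emph{cocycle} over $f$ is a smooth complex vector bundle $V\to M$ with a smooth family of isomorphisms $G_x\colon V_{fx}\to V_x$. It acts on sections by
\[
(Lu)(x)=G_x\,u(fx),\qquad (L^ku)(x)=G^k_x\,u(f^kx),\qquad G^k_x=G_xG_{fx}\cdots G_{f^{k-1}x}.
\]
An \emph{eigensection} is a section $s$ with $Ls=\lambda s$ for some $\lambda\in\CC^*$. Direct sums, duals and tensor products of cocycles are cocycles. We regard $TM\otimes\CC$ as a cocycle with $G=(Df)^{-1}$, so that $L=f^*$ on all tensors.

We say that $V$ has \emph{constant periodic data} $\lambda_1,\dots,\lambda_r$ if, for every $k\ge1$ and every $p\in\Fix f^k$, the eigenvalues of $G^k_p$ are $\lambda_1^k,\dots,\lambda_r^k$. No condition is imposed on Jordan blocks. We say that $f$ has constant periodic data if $TM\otimes\CC$ does.

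\begin{example}[Affine maps]\label{ex affine}
The derivative of an affine automorphism of a nilmanifold is constant in a left-invariant frame. Hence such a map has constant periodic data.
\end{example}

\begin{example}[Triangular cocycles]
Let $\CC_\lambda$ be the trivial line bundle with $Lu=\lambda\, u\circ f$. Call $V$ \emph{triangular} if it has a flag of smooth invariant subbundles $0=V_0\subset\dots\subset V_r=V$ with $V_j/V_{j-1}$ smoothly isomorphic to $\CC_{\lambda_j}$. A triangular cocycle has constant periodic data.
\end{example}

\subsection{Main results}

\begin{mainthm}\label{thm A}
Let $f$ be a holomorphic Anosov diffeomorphism of a compact complex manifold $X$. The following are equivalent.
\begin{enumerate}
\item $f$ is affine.
\item Some iterate of $f$ lifts to a map of a finite cover of $X$ with constant periodic data.
\item Some iterate of $f$ lifts to a map $g$ of a finite cover of $X$ such that, for each $k\geq 1$, the trace of $Dg^k$ takes the same value at all fixed points of $g^k$.
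\end{enumerate}
\end{mainthm}

Theorem~\ref{thm A} fails in the real-analytic category. The skew products
\begin{equation}\label{eq llave}
(x,y)\longmapsto(Ax+\varphi(y),By)
\end{equation}
of de la Llave \cite{lla92} on $\mathbb T^4$ have constant periodic data, but in general they are not $C^1$-conjugate to an affine map. The following theorem describes the structure that survives in such examples. It is the first step towards Theorem~\ref{thm A}.

\begin{mainthm}\label{thm B}
Let $f$ be a $C^\infty$ Anosov diffeomorphism preserving a smooth volume, and let $V$ be a cocycle over $f$ with constant periodic data.
\begin{itemize}
\item The cocycle $V$ is triangular.
\item If $f$, $V$ and $G$ are holomorphic, then the flag and the isomorphisms $V_j/V_{j-1}\cong\CC_{\lambda_j}$ can be chosen holomorphic.
\end{itemize}
\end{mainthm}

\begin{remark}
For H\"older cocycles with constant periodic data, DeWitt--Gogolev \cite{dg24} constructed a dominated splitting according to the moduli of the $\lambda_j$. Its summands are in general only H\"older, even for \eqref{eq llave}. The flag in Theorem~\ref{thm B} is $C^\infty$, and it need not be ordered by modulus. We use their theorem in Lemma~\ref{lem nonvanishing}.
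\end{remark}

\subsection{An application to topological conjugacies}
In the smooth category, periodic data rigidity is known under irreducibility assumptions on the algebraic model; see \cite{dg24,ks26,wan26} for tori. In the holomorphic category no such assumption is needed, and the model may be any infra-nilmanifold.

\begin{coralph}\label{cor conj}
Let $f\colon X\to X$ be a holomorphic Anosov diffeomorphism, and let $h$ be a topological conjugacy from $f$ to an affine Anosov automorphism $A$ of a real infra-nilmanifold. Suppose that $Df^k_p$ and $DA^k_{h(p)}$ have the same characteristic polynomial for all $k\geq 1$ and $p\in\Fix f^k$. Then $h$ is a $C^\infty$ diffeomorphism, and it carries the complex structure of $X$ to a left-invariant one.
\end{coralph}

\subsection{Applications to infra-nilmanifolds}
All known Anosov diffeomorphisms live on manifolds homeomorphic to infra-nilmanifolds. There, condition (3) of Theorem~\ref{thm A} follows from a condition on $X$ that does not involve $f$.

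\begin{coralph}\label{cor hodge}
Let $X$ be a compact complex manifold homeomorphic to an infra-nilmanifold. Suppose that the Hodge numbers $h^{0,q}$ and $h^{1,q}$ are bounded over all finite covers of $X$. Then every holomorphic Anosov diffeomorphism of $X$ is affine.
\end{coralph}

The hypothesis is necessary, because invariant forms compute the Dolbeault cohomology of complex nilmanifolds \cite{hst26}. The last step in the proof of Theorem~\ref{thm A} also answers a question raised in \cite[Section~1.2]{zha26b}.

\begin{coralph}\label{cor dist}
Let $f$ be a holomorphic Anosov diffeomorphism of a compact complex manifold homeomorphic to an infra-nilmanifold. If $E^s$ and $E^u$ are holomorphic, then $f$ is affine.
\end{coralph}

\subsection{Further questions}
By Theorem~\ref{thm A}, Problem~\ref{problem} is now the problem of showing that periodic data are constant. Two intermediate steps are the following.

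\begin{question}\label{q moduli}
Is a holomorphic Anosov diffeomorphism affine as soon as all its periodic orbits have the same Lyapunov exponents?
\end{question}

Our method needs the arguments of the multipliers as well as their moduli; see Section~\ref{sec example}.

\begin{question}
Let $X$ be homeomorphic to a nilmanifold and carry a holomorphic Anosov diffeomorphism. Is $H^q(X,\Omega^p\otimes\rho)=0$ for all $p,q$ and every nontrivial irreducible local system $\rho$ with finite monodromy?
\end{question}

By Corollary~\ref{cor hodge}, a positive answer would solve Problem~\ref{problem} on infra-nilmanifolds.

\section{Preliminaries}

\subsection{Constant periodic data}

\begin{lemma}\label{lem volume}
A $C^\infty$ Anosov diffeomorphism $f$ with constant periodic data preserves a smooth volume.
\end{lemma}
\begin{proof}
There are constants $a,b>0$ such that the unstable and stable Jacobians along each orbit of period $k$ are $e^{ka}$ and $e^{-kb}$. Let $\Lambda$ be a basic set. By the Liv\v sic theorem, the pressure on $\Lambda$ of minus the logarithm of the unstable Jacobian is $h_{\rm top}(f|_\Lambda)-a$. By \cite[Theorem~4.11]{bow75}, we get $h_{\rm top}(f|_\Lambda)\le a$, with equality exactly when $\Lambda$ is an attractor. Likewise $h_{\rm top}(f|_\Lambda)\le b$, with equality exactly when $\Lambda$ is a repeller.

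Both an attractor and a repeller exist, so $a=b$ and every attractor is a repeller. Such a set is open and closed, so $f$ is transitive. Since the Jacobian along every periodic orbit is one, $f$ preserves a volume with positive $C^\infty$ density \cite{lmm86}.
\end{proof}

In the rest of this section and in Sections~\ref{sec trace} and \ref{sec B}, the map $f$ preserves a smooth probability volume $m$. In particular, $f$ is mixing and its stable leaves are dense.

\begin{lemma}\label{lem nonvanishing}
Let $V$ have constant periodic data. A smooth eigensection of $V$ vanishes either everywhere or nowhere.
\end{lemma}
\begin{proof}
Let $Ls=\lambda s$. Pull everything back to a transitive subshift of finite type by a Markov coding. By \cite{dg24}, the pulled-back cocycle has a dominated splitting into H\"older subbundles $V^\chi$, one for each value $\chi$ of $\log|\lambda_j|$. By \cite[Theorem~1.3]{kal11}, for each $\delta>0$ we have
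\[
\|G^k|_{V^\chi}\|\le C_\delta\, e^{k\chi+|k|\delta}\qquad(k\in\ZZ).
\]
The components of $s$ are bounded and satisfy $s^\chi=\lambda^{-k}L^ks^\chi$ for all $k\in\ZZ$. Hence $s^\chi=0$ unless $\chi=\log|\lambda|$. Returning to $M$, we obtain
\[
|s(y)|\le C'_\delta\, e^{k\delta}\,|s(f^ky)|\qquad(y\in M,\ k\ge0).
\]
If $s(x)=0$, then $s$ vanishes on the orbit of $x$. So for $y\in W^s(x)$ the quantity $|s(f^ky)|$ decays at a fixed exponential rate. Taking $\delta$ small gives $s(y)=0$. Since $W^s(x)$ is dense, $s=0$.
\end{proof}

\subsection{Ruelle resonances}
We use $m$ to pair sections of $V$ with sections of $V^*$. The transpose $L^t$ is then the operator of a cocycle over $f^{-1}$. Let $\Sigma^+$ and $\Sigma^-$ be the sets of nonzero covectors that annihilate $E^s$ and $E^u$, respectively. They are disjoint. Two distributions can be paired when their wavefront sets $\WF$ contain no opposite covectors.

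\begin{proposition}[Faure--Roy--Sj\"ostrand]\label{prop res}
Let $V$ be a cocycle over $f$. There are finite-rank operators
\[
\Pi_\mu=\sum_a s_{\mu,a}\,\langle\,\cdot\,,c_{\mu,a}\rangle\quad(\mu\in\CC^*),\qquad \WF(s_{\mu,a})\subset\Sigma^+,\quad \WF(c_{\mu,a})\subset\Sigma^-,
\]
with the following properties.
\begin{enumerate}
\item For each $\eps>0$, only finitely many $\Pi_\mu$ with $|\mu|\ge\eps$ are nonzero.
\item We have $\Pi_\mu^2=\Pi_\mu$, $L\Pi_\mu=\Pi_\mu L$, and $\Pi_\mu\Pi_\nu=0$ for $\mu\ne\nu$. The operator $L-\mu$ is nilpotent on the range of $\Pi_\mu$.
\item Let $u$ and $v$ be distributional sections of $V$ and $V^*$ with $\WF(u)\cap\Sigma^-=\emptyset$ and $\WF(v)\cap\Sigma^+=\emptyset$. Then, for each $\eps>0$,
\begin{equation}\label{eq expansion}
\langle L^ku,v\rangle=\sum_{|\mu|\ge\eps}\langle L^k\Pi_\mu u,v\rangle+o(\eps^k)\qquad(k\to+\infty).
\end{equation}
\end{enumerate}
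\end{proposition}

This is the content of \cite[Sections~3--5]{frs08}. The results there are written for functions. As noted in \cite[Section~2.1]{frs08}, they hold for vector bundles: one quantizes the same scalar escape function times the identity. See also \cite{bt08}.

Let us indicate why \eqref{eq expansion} holds for distributions. For each $N$, the cited work gives a Hilbert space $H_N$ whose Sobolev order is $-N$ near $\Sigma^+$ and $N$ near $\Sigma^-$, on conic neighborhoods independent of $N$. The operator $L$ is bounded on $H_N$, with essential spectral radius at most $Ce^{-cN}$. The $\Pi_\mu$ are its spectral projections, and they do not depend on $N$. Their ranges lie in $H_N$ for all large $N$. The union of the wavefront sets of a range is thus an invariant set avoiding a neighborhood of $\Sigma^-$, so it lies in $\Sigma^+$. The same applies to $L^t$. For $u,v$ as in (3) and $k_0$ large, the wavefront sets of $L^{k_0}u$ and $(L^t)^{k_0}v$ lie in the above neighborhoods of $\Sigma^+$ and $\Sigma^-$. These distributions therefore belong to $H_N$ and $H_N^*$ for large $N$, and \eqref{eq expansion} follows from the spectral decomposition.

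Put $\Pi^\eps=\sum_{|\mu|\ge\eps}\Pi_\mu$. Its range is finite-dimensional and equals $\Pi^\eps C^\infty(V)$. A finite sum $\sum_{|\mu|\ge\eps}p_\mu(k)\mu^k$ with polynomial coefficients is $o(\eps^k)$ only if all $p_\mu$ vanish. So the expansion \eqref{eq expansion} is unique, and we obtain the following.
\begin{itemize}
\item[(R1)] A differential operator commuting with $L$ commutes with each $\Pi_\mu$.
\item[(R2)] If $v$ is smooth and $L^tv=v$, then $\langle u,v\rangle=\langle\Pi^\eps u,v\rangle$ for $\eps<1$ and $u$ as in (3).
\item[(R3)] For the cocycle $\CC_\lambda$ we have $\Pi_\lambda u=\int u\,dm$, because $f$ is mixing.
\item[(R4)] The projections of $L^t$ are the $\Pi_\mu^t$. For an external tensor product of cocycles over a product of Anosov diffeomorphisms, $\Pi_\nu$ is the sum of the operators $\Pi_{\mu_1}\otimes\dots\otimes\Pi_{\mu_l}$ with $\mu_1\cdots\mu_l=\nu$.
\end{itemize}
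For (R4), apply \eqref{eq expansion} to products of smooth sections; these span a dense subspace.

\subsection{Complex nilmanifolds}\label{sec nil}
Let $N$ be a simply connected nilpotent real Lie group with a left-invariant complex structure, and let $\Gamma$ be a lattice in $N$. The quotient $\Gamma\backslash N$ is a \emph{complex nilmanifold}. A map is \emph{affine} if it lifts to a composition of an automorphism of $N$ and a translation. A \emph{complex infra-nilmanifold} is a quotient of a complex nilmanifold by a free action of a finite group of holomorphic affine maps.

We shall recognize complex nilmanifolds by the next lemma. The argument is modeled on the one for affine manifolds with unipotent holonomy \cite{fgh81}.

\begin{lemma}\label{lem group}
Let $X=\Gamma\backslash\CC^n$ be a compact complex manifold with deck group $\Gamma$. Let $U$ be a finite-dimensional $\Gamma$-invariant space of polynomials that contains the coordinate functions. Suppose that $\Gamma$ acts on $U$ by a unipotent group of matrices. Then $X$ is a complex nilmanifold $\Gamma\backslash N$. Moreover, every biholomorphism of $\CC^n\cong N$ that normalizes $\Gamma$ and preserves $U$ is affine.
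\end{lemma}
\begin{proof}
Evaluation embeds $\CC^n$ equivariantly in $U^*$, as the graph of a polynomial map. Let $N$ be the real Zariski closure of $\Gamma$ in $\mathrm{GL}(U^*)$. It is a simply connected nilpotent group of complex-linear maps. It preserves the image of $\CC^n$, because that image is algebraic. So $N$ acts holomorphically on $\CC^n$.

Since $\Gamma$ acts properly discontinuously, it is discrete in $N$. Being Zariski dense, it is a cocompact lattice \cite[Theorem~2.1]{rag72}. Hence $N$ acts properly. Its stabilizers are compact, so they are trivial. The closed aspherical manifolds $X$ and $\Gamma\backslash N$ have the same fundamental group, so $\dim N=2n$. Thus all orbits are open, and the action is simply transitive. An orbit map identifies $\CC^n$ with $N$, and the complex structure becomes left-invariant.

A biholomorphism as in the statement acts linearly on $U^*$ and normalizes $\Gamma$. It therefore normalizes $N$, which means that it is affine.
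\end{proof}

\section{Proofs}
We first let differential operators act on resonant states, and show that the traces of this action are determined by periodic orbits. For a cocycle with constant periodic data, these are the traces of a constant diagonal cocycle. The Brauer--Nesbitt theorem then produces a resonant state that behaves like the constant function $1$, and this state turns out to be smooth. Applied to the tangent bundle, this yields a flag of holomorphic foliations, from which we build polynomial coordinates on the universal cover.

\subsection{Flat traces}\label{sec trace}
Let $E$ be a cocycle, and let $P_1,\dots,P_l$ be differential operators on $C^\infty(E)$. For $\mathbf n\in\NN^l$, with $\NN=\{0,1,\dots\}$, put $|\mathbf n|=n_1+\dots+n_l$ and
\[
\cW_{\mathbf n}=P_1L^{n_1}P_2L^{n_2}\cdots P_lL^{n_l}.
\]
This is a differential operator composed with $L^{|\mathbf n|}$. Its Schwartz kernel is conormal to the graph of $f^{|\mathbf n|}$, which is transverse to the diagonal when $|\mathbf n|\ge1$. Restricting the kernel to the diagonal and taking the fiberwise trace gives a distribution $\kappa$ supported on $\Fix f^{|\mathbf n|}$. The \emph{flat trace} \cite{ab67} is $\tr^\flat\cW_{\mathbf n}=\langle\kappa,1\rangle$. It is unchanged under conjugation by $L$.

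\begin{lemma}\label{lem trace}
The numbers $\tr^\flat\cW_{\mathbf n}$, $|\mathbf n|\geq1$, determine the numbers
\[
\tr\bigl(P_1L^{n_1}\Pi^\eps\,P_2L^{n_2}\Pi^\eps\cdots P_lL^{n_l}\Pi^\eps\bigr)
\]
for all $\eps>0$ and $\mathbf n\in\NN^l$.
\end{lemma}
\begin{proof}
Following an idea of Liverani--Tsujii \cite{lt06}, we write flat traces as correlations for a product system. Fix $\mathbf j\in\NN^l$, and let $K_i(x_i,y_i)$ be the kernel of $P_iL^{j_i}$. The kernel of $L^kP_iL^{j_i}L^k$ is $(L\otimes L^t)^kK_i$. The operator $\mathbf L=(L\otimes L^t)^{\otimes l}$ comes from a cocycle over the Anosov diffeomorphism $g=(f\times f^{-1})^{\times l}$ of $M^{2l}$. Let $K=K_1\otimes\dots\otimes K_l$. Let $\Delta$ be the tensor product of the kernels of the identity of $E$ in the variables $(y_i,x_{i+1})$, with indices modulo $l$. Then
\[
\tr^\flat\cW_{\mathbf j+2k\mathbf 1}=\langle\mathbf L^kK,\Delta\rangle,\qquad \mathbf 1=(1,\dots,1).
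\]

Write covectors on $M^{2l}$ as $(\xi_i,\eta_i)_i$. On $\WF(K)$ we have $\xi_i=-(Df^{j_i})^t\eta_i$. On the cone $\Sigma^-$ of $g$, each $\xi_i$ annihilates $E^u$ and each $\eta_i$ annihilates $E^s$. Together these force $\xi_i=\eta_i=0$, so $\WF(K)\cap\Sigma^-=\emptyset$. In the same way, the relations $\eta_i=-\xi_{i+1}$ give $\WF(\Delta)\cap\Sigma^+=\emptyset$. We may therefore apply \eqref{eq expansion} to $g$. Using (R4) and $\Pi_\mu\Pi_\nu=0$ for $\mu\neq\nu$, we find for each $\delta>0$
\begin{equation}\label{eq flat}
\tr^\flat\cW_{\mathbf j+2k\mathbf 1}=\sum_{|\mu_1\cdots\mu_l|^2\ge\delta}T_{\boldsymbol\mu}(\mathbf j+2k\mathbf 1)+o(\delta^k),
\end{equation}
where
\[
T_{\boldsymbol\mu}(\mathbf n)=\tr\bigl(P_1L^{n_1}\Pi_{\mu_1}\cdots P_lL^{n_l}\Pi_{\mu_l}\bigr).
\]
The sum is finite, and $T_{\boldsymbol\mu}(\mathbf n)$ is $\mu_1^{n_1}\cdots\mu_l^{n_l}$ times a polynomial in $\mathbf n$.

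For $t>0$, let $S_t$ be the sum of the $T_{\boldsymbol\mu}$ with $|\mu_1\cdots\mu_l|=t$. By uniqueness of the expansion \eqref{eq flat}, the flat traces determine the exponential polynomial $k\mapsto S_t(\mathbf j+2k\mathbf 1)$, and so its value at $k=0$. Thus they determine $S_t$ on $\NN^l$. Exponential polynomials on $\NN^l$ with distinct $\boldsymbol\mu$ are linearly independent, so each $T_{\boldsymbol\mu}$ is determined. It remains to sum over $|\mu_1|,\dots,|\mu_l|\ge\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{thm B}}\label{sec B}
We treat two settings at once.
\begin{itemize}
\item[(S)] $V$ is any cocycle. We let $\cO$ be the sheaf of smooth functions, $W=V^*$, and $D=0$.
\item[(H)] $f$ is holomorphic, and $\cK\subset T^{1,0}M$ is an invariant involutive holomorphic subbundle, possibly zero. We let $\cO$ be the sheaf of holomorphic functions that are constant along $\cK$. The cocycle $V$ is \emph{$\cK$-basic}: it is equipped with local frames in which the transition matrices and the matrices of $G$ have entries in $\cO$. We let $W=(T^{0,1}M\oplus\cK)^*$. In the given frames, we define $D\colon C^\infty(V)\to C^\infty(V\otimes W)$ as the exterior derivative restricted to $T^{0,1}M\oplus\cK$.
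\end{itemize}
In both settings, $W$ is a cocycle, and $D$ is well defined and commutes with $L$. In setting (H), a distributional solution of $Ds=0$ satisfies $\bar\partial s=0$. It is therefore holomorphic, with coefficients in $\cO$.

\begin{proposition}\label{prop section}
In either setting, suppose that $V$ has constant periodic data $\lambda_1,\dots,\lambda_r$, with $r\ge1$. Then $V$ has a smooth nowhere vanishing section $s$ with $Ds=0$ and $Ls=\lambda_is$ for some $i$.
\end{proposition}
\begin{proof}
Put $E=\CC_1\oplus W$. We call the following operators on sections of $V\otimes E=V\oplus(V\otimes W)$ \emph{letters}:
\[
\id_V\otimes\sigma\quad\text{for }\sigma\in C^\infty(\End E),\qquad\text{and}\qquad (u,w)\mapsto(0,Du).
\]
The last one is again denoted by $D$. Keeping $E$ fixed, we can define the same letters with $V$ replaced by $\CC_1$, by $\CC_{\lambda_i}$, or by $V^0=\bigoplus_i\CC_{\lambda_i}$. For a sequence of letters $P_1,\dots,P_l$, write $\cW_{\mathbf n}(V)$ for the corresponding operator on $V\otimes E$, and $\kappa(V)$ for the distribution that defines its flat trace.

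\smallskip\noindent\emph{Step 1: $\tr^\flat\cW_{\mathbf n}(V)=\tr^\flat\cW_{\mathbf n}(V^0)$.}
Let $k=|\mathbf n|\geq1$ and $p\in\Fix f^k$. Choose frames of $V$ near the points of the orbit of $p$, taken among the given ones in setting (H). Functions in $\cO$ commute with all letters, and $f^*$ preserves $\cO$. Hence $\cW_{\mathbf n}(V)=G^k\otimes\cW_{\mathbf n}(\CC_1)$ near $p$, where $G^k$ is a matrix with entries in $\cO$. Consequently
\[
\kappa(V)=(\tr G^k)\,\kappa(\CC_1)\quad\text{near }p.
\]
For the same reason, $\cW_{\mathbf n}(\CC_1)(\varphi u)=(\varphi\circ f^k)\,\cW_{\mathbf n}(\CC_1)u$ near $p$ for every germ $\varphi\in\cO_p$. Restricting the kernels to the diagonal gives
\begin{equation}\label{eq annihilate}
(\varphi\circ f^k-\varphi)\,\kappa(\CC_1)=0\quad\text{near }p.
\end{equation}

Let $z=(z_1,\dots,z_d)$ be coordinates centered at $p$: real coordinates in setting (S), and holomorphic coordinates on the local leaf space of $\cK$ in setting (H). Since $1$ is not an eigenvalue of $Df^k_p$, the functions $z_j\circ f^k-z_j$ form another such system of coordinates. They therefore generate the maximal ideal of $\cO_p$. By \eqref{eq annihilate}, this ideal annihilates $\kappa(\CC_1)$. So near $p$ we have
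\[
\kappa(V)=(\tr G^k_p)\,\kappa(\CC_1)=(\lambda_1^k+\dots+\lambda_r^k)\,\kappa(\CC_1)=\kappa(V^0).
\]
Summing over $p$ proves the claim.

\smallskip\noindent\emph{Step 2: a module of resonant states.}
Fix $0<\eps<\min(1,|\lambda_1|,\dots,|\lambda_r|)$. Let $\cM$ be the range of $\Pi^\eps$ for the cocycle $V\otimes E$, and let $\cM_i$ be the range of $\Pi^\eps$ for $\CC_{\lambda_i}\otimes E$. Let $\mathfrak A$ be the free unital $\CC$-algebra generated by the letters and the symbol $L$. It acts on these finite-dimensional spaces: a letter $P$ acts as $\Pi^\eps P$, and $L$ acts as itself. By (R1), a letter commuting with $L$ acts as itself.

By Step 1 and Lemma~\ref{lem trace}, every element of $\mathfrak A$ has the same trace on $\cM$ and on $\bigoplus_i\cM_i$. In characteristic zero, finite-dimensional modules with the same character have the same composition factors \cite[Theorem~7.19]{lam01}.

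Each $\cM_i$ is simple. Indeed, it contains the constant section $e=(1,0)$, which satisfies $Le=\lambda_ie$ and $De=0$. Every smooth section of $E$ has the form $\sigma e$, so $e$ generates $\cM_i$. Now let $t\in\cM_i$ be nonzero. Choose a smooth section $\beta$ of $E^*$ with $\langle t,\beta\rangle\ne0$, and put $\sigma=e\otimes\beta$. By (R3),
\[
\Pi_{\lambda_i}\Pi^\eps(\sigma t)=\langle t,\beta\rangle\,e .
\]
On $\cM_i$ the projection $\Pi_{\lambda_i}$ is a polynomial in $L$. So the submodule generated by $t$ contains $e$, as required.

It follows that a simple submodule of $\cM$ is isomorphic to some $\cM_i$. Let $\iota\colon\cM_i\to\cM$ be an injective homomorphism of $\mathfrak A$-modules, and put $s=\iota(e)\neq0$. The projection of $E$ onto $\CC_1$ is a letter that commutes with $L$ and fixes $e$. Hence $s$ is a distributional section of $V$. Moreover,
\[
Ls=\lambda_is,\qquad Ds=0,\qquad \WF(s)\subset\Sigma^+.
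\]

\smallskip\noindent\emph{Step 3: $s$ is smooth.}
In setting (H) this follows from $Ds=0$. In setting (S), let $\alpha$ be a smooth section of $W=V^*$, and consider the letter $\sigma(u,w)=(0,u\alpha)$. Since $\iota$ commutes with its action,
\[
\Pi^\eps(s\otimes\alpha)=\iota(\Pi^\eps\alpha),
\]
where the projection on the right is that of $\CC_{\lambda_i}\otimes V^*$. The contraction $V\otimes V^*\to\CC$ is a smooth invariant section $v$ of $(V\otimes V^*)^*$. By (R2),
\[
\langle s,\alpha\rangle=\langle s\otimes\alpha,v\rangle=\langle\iota(\Pi^\eps\alpha),v\rangle .
\]
Thus the functional $\alpha\mapsto\langle s,\alpha\rangle$ factors through $\Pi^\eps$. So $s$ is a finite linear combination of the distributions $c_{\mu,a}$ associated with $\CC_{\lambda_i}\otimes V^*$. This gives $\WF(s)\subset\Sigma^-\cap\Sigma^+=\emptyset$, and $s$ is smooth.

Finally, $s$ vanishes nowhere by Lemma~\ref{lem nonvanishing}.
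\end{proof}

The section $s$ spans an invariant subbundle isomorphic to $\CC_{\lambda_i}$. The quotient has constant periodic data $(\lambda_j)_{j\ne i}$. Induction on the rank, in setting (S) and in setting (H) with $\cK=0$, proves the two assertions of Theorem~\ref{thm B}. \qed

\smallskip
We record a consequence.

\begin{lemma}\label{lem kernel}
Let $V$ and $V'$ have constant periodic data, and let $\phi$ be a smooth eigensection of $\Hom(V,V')$. Then $\ker\phi$ is an invariant subbundle with constant periodic data.
\end{lemma}
\begin{proof}
Let $(V_j)$ be a flag as in Theorem~\ref{thm B}. For all $a$ and $j$, the map $\Lambda^a(\phi|_{V_j})$ is an eigensection of $\Hom(\Lambda^aV_j,\Lambda^aV')$, which has constant periodic data. By Lemma~\ref{lem nonvanishing}, each $\phi|_{V_j}$ has constant rank. So the spaces $V_j\cap\ker\phi$ form invariant subbundles. Their successive quotients are zero or isomorphic to $\CC_{\lambda_j}$.
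\end{proof}

\subsection{A flag of holomorphic foliations}\label{sec flag}
In this subsection and the next, $f$ is a holomorphic Anosov diffeomorphism of a compact complex manifold $X$ of dimension $n$. We assume that $f$ has constant periodic data and a fixed point $p$. By Lemma~\ref{lem volume}, the results above apply.

If $V'\subset V$ are cocycles with constant periodic data, then the data of $V'$ form part of the data of $V$, as one sees at $p$. Hence $V/V'$ has constant periodic data too.

Call a subbundle of $T^{1,0}X$ \emph{admissible} if it is holomorphic, involutive and invariant, and has constant periodic data. The zero subbundle is admissible. So is $T^{1,0}X$, by Lemma~\ref{lem kernel} applied to the endomorphism $J-i$ of $TX\otimes\CC$. The next lemma is a dynamical counterpart of Salamon's theorem \cite{sal01} on closed $(1,0)$-forms on nilpotent Lie algebras.

\begin{lemma}\label{lem closed}
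Let $\cF\ne0$ be admissible. There is a nowhere vanishing holomorphic section $\alpha$ of $\cF^*$ that is closed along the leaves of $\cF$ and satisfies $f^*\alpha=\mu\alpha$ with $|\mu|\ne1$. Its kernel is admissible.
\end{lemma}
\begin{proof}
Choose an admissible subbundle $\cK\subsetneq\cF$ of maximal rank. Use local holomorphic coordinates $(x,y,w)$ in which $\cK$ is spanned by the $\partial_x$, and $\cF$ by the $\partial_x$ and $\partial_y$. Both $f$ and the changes between such coordinates have the form
\[
(x,y,w)\longmapsto\bigl(x'(x,y,w),\,y'(y,w),\,w'(w)\bigr).
\]
So the frames $dy_j|_\cF$ make $(\cF/\cK)^*$ a $\cK$-basic cocycle. Proposition~\ref{prop section} gives a nowhere vanishing holomorphic section
\[
\alpha=\sum_j\alpha_j(y,w)\,dy_j|_\cF,\qquad f^*\alpha=\mu\alpha .
\]
The number $\mu$ is an eigenvalue of $Df_p$, so $|\mu|\ne1$.

Let $\omega$ be the exterior derivative of $\alpha$ along the leaves of $\cF$. Then $f^*\omega=\mu\omega$, and the kernel $\cK'$ of $\omega\colon\cF\to\cF^*$ contains $\cK$. By Lemma~\ref{lem kernel}, $\cK'$ is an invariant holomorphic subbundle with constant periodic data. It is involutive because $\omega$ is closed along the leaves. Thus $\cK'$ is admissible.

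Suppose that $\omega\ne0$. By maximality $\cK'=\cK$, so $\omega$ is nondegenerate on $\cF/\cK$. There is then a unique vector $Z\in(\cF/\cK)_p$ with $\omega_p(Z,\cdot)=\alpha_p$, and $Z\ne0$. Since $f^*$ multiplies $\alpha$ and $\omega$ by the same number, $Df_p$ fixes $Z$. This contradicts hyperbolicity.

Hence $\omega=0$, and $\ker\alpha$ is involutive. It has constant periodic data by Lemma~\ref{lem kernel}.
\end{proof}

Applying Lemma~\ref{lem closed} repeatedly, we obtain invariant holomorphic foliations
\[
T^{1,0}X=\cF_0\supset\cF_1\supset\dots\supset\cF_n=0
\]
and nowhere vanishing holomorphic sections $\alpha_j$ of $\cF_{j-1}^*$, closed along the leaves, with
\begin{equation}\label{eq flag}
\ker\alpha_j=\cF_j,\qquad f^*\alpha_j=\mu_j\alpha_j,\qquad|\mu_j|\ne1 .
\end{equation}

\subsection{Polynomial coordinates on the universal cover}\label{sec poly}
Let $\pi\colon\wX\to X$ be the universal cover, $\Gamma$ its deck group, and $I$ the augmentation ideal of $\CC[\Gamma]$. Call a function on $\wX$ \emph{unipotent} if it is annihilated by some power of $I$. The unipotent holomorphic functions form an algebra $\cP$.

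\begin{proposition}\label{prop poly}
There is a biholomorphism $z=(z_1,\dots,z_n)\colon\wX\to\CC^n$ such that $\cP=\CC[z_1,\dots,z_n]$. For each $k$, the holomorphic functions annihilated by $I^k$ form a finite-dimensional space.
\end{proposition}
\begin{proof}
Let $\cO_j$ be the sheaf of holomorphic functions that are constant along $\cF_j$. Thus $\cO_0=\CC$ and $\cO_n=\cO_X$. For a section $\varphi$ of $\cO_j$, define $\partial_j\varphi$ by
\[
d\varphi|_{\cF_{j-1}}=(\partial_j\varphi)\,\alpha_j .
\]
Locally, $\alpha_j$ has a holomorphic leafwise primitive $t$. If $w$ denotes transverse coordinates for $\cF_{j-1}$, then $\cO_j$ consists of the holomorphic functions of $(t,w)$, and $\partial_j=\partial/\partial t$. So there is an exact sequence of sheaves
\begin{equation}\label{eq exact}
0\longrightarrow\cO_{j-1}\longrightarrow\cO_j\xrightarrow{\ \partial_j\ }\cO_j\longrightarrow0 .
\end{equation}

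Let $\cO_j^{(k)}$ be the sheaf on $X$ whose sections over $\Omega$ are the sections of $\cO_j$ on $\pi^{-1}\Omega$ annihilated by $I^k$. It is the tensor product of $\cO_j$ with the local system $R_k$ of functions on $\Gamma$ annihilated by $I^k$. This local system has finite rank, because $\Gamma$ is finitely generated. The sequence \eqref{eq exact} remains exact after tensoring with $R_k$. The sheaf $\cO_n^{(k)}$ is a holomorphic vector bundle, so its cohomology is finite-dimensional. This proves the last assertion. By descending induction on $j$, all the spaces $H^q(X,\cO_j^{(k)})$ are finite-dimensional.

A lift $F$ of $f$ normalizes $\Gamma$, so it acts invertibly on these spaces. By \eqref{eq flag} we have $\partial_jF^*=\mu_jF^*\partial_j$. Thus $\partial_j$ is conjugate to $\mu_j\partial_j$ on $H^q(X,\cO_j^{(k)})$. Since $|\mu_j|\ne1$, it is nilpotent. Hence $\partial_j$ is locally nilpotent on the direct limit
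\[
H^q_j=\varinjlim_kH^q(X,\cO_j^{(k)}).
\]
The long exact sequences pass to the limit and give
\begin{equation}\label{eq long}
0\to H^0_{j-1}\to H^0_j\xrightarrow{\partial_j}H^0_j\to H^1_{j-1}\to H^1_j\xrightarrow{\partial_j}H^1_j .
\end{equation}

We have $H^0_0=\CC$, and we claim that $H^1_0=0$. Indeed, $H^1(X,R_k)=H^1(\Gamma,R_k)$. Every $1$-cocycle with values in the module of all functions on $\Gamma$ has the form $\gamma\mapsto(\gamma-1)\varphi$. If its values lie in $R_k$, then $\varphi\in R_{k+1}$. So the map $H^1(\Gamma,R_k)\to H^1(\Gamma,R_{k+1})$ is zero, which proves the claim.

Suppose now that $H^1_{j-1}=0$. By \eqref{eq long}, the operator $\partial_j$ is injective on $H^1_j$. Being locally nilpotent, it forces $H^1_j=0$. Also by \eqref{eq long}, there is $z_j\in H^0_j$ with $\partial_jz_j=1$. As $\partial_j$ is locally nilpotent on $H^0_j$ with kernel $H^0_{j-1}$, we get $H^0_j=H^0_{j-1}[z_j]$. By induction, $\cP=H^0_n=\CC[z_1,\dots,z_n]$.

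The function $z_j$ is constant along $\cF_j$, and $dz_j|_{\cF_{j-1}}=\alpha_j$. So $z$ is a local biholomorphism. To see that it is bijective, we show by induction that all fibers of $(z_1,\dots,z_j)\colon\wX\to\CC^j$ are nonempty and connected. Let $S$ be a fiber of $(z_1,\dots,z_{j-1})$; it is a leaf of $\cF_{j-1}$. Choose smooth real vector fields $Y_1,Y_2$ on $X$, tangent to the leaves of $\cF_{j-1}$, with $\alpha_j(Y_1)=1$ and $\alpha_j(Y_2)=i$. Their lifts to $\wX$ are complete. The corresponding flows $\phi^1,\phi^2$ preserve $S$ and translate $z_j$. Therefore
\[
(a+ib,\,x)\longmapsto\phi^2_b\phi^1_a(x)
\]
is a diffeomorphism from $\CC\times(S\cap\{z_j=0\})$ onto $S$, under which $z_j$ becomes the first projection. So the fibers of $z_j|_S$ are nonempty and connected. For $j=n$, each fiber is also discrete, hence a single point.
\end{proof}

\subsection{Proof of Theorem \ref{thm A}}
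By Example~\ref{ex affine}, (1) implies (2). Clearly (2) implies (3).

Assume (3). Replacing $g$ by an iterate, we may suppose that it has a fixed point, with eigenvalues $\lambda_i$. If $g^kp=p$, then $\tr(Dg^k_p)^l=\sum_i\lambda_i^{kl}$ for all $l\ge1$. So the eigenvalues of $Dg^k_p$ are the $\lambda_i^k$, and (2) holds.

Assume (2), and let $X_0$ be the finite cover. Choose a characteristic subgroup $\Gamma$ of finite index in $\pi_1(X)$ that is contained in $\pi_1(X_0)$. The given map of $X_0$ lifts to $X_1=\Gamma\backslash\wX$, and the lift has constant periodic data. Some iterate of it has a fixed point, so Proposition~\ref{prop poly} applies to $X_1$.

Choose $k$ such that $I^k$ annihilates $z_1,\dots,z_n$. Let $U$ be the space of all holomorphic functions on $\wX$ annihilated by $I^k$. It is a finite-dimensional space of polynomials in $z$, on which $\Gamma$ acts unipotently. By Lemma~\ref{lem group}, $X_1$ is a complex nilmanifold $\Gamma\backslash N$.

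The elements of $\pi_1(X)$ and the lifts of $f$ to $\wX$ normalize $\Gamma$, because $\Gamma$ is characteristic. They therefore preserve $U$, and by Lemma~\ref{lem group} they are affine. Thus the finite group $\pi_1(X)/\Gamma$ acts freely on $\Gamma\backslash N$ by holomorphic affine maps. The quotient $X$ is a complex infra-nilmanifold, and $f$ is an affine automorphism of it. \qed

\subsection{Proof of Corollary \ref{cor conj}}
Lift $A$ to a finite cover that is a nilmanifold, and lift $f$ and $h$ accordingly. The lift of $f$ has constant periodic data. By Theorem~\ref{thm A}, we may assume that $X$ is a complex infra-nilmanifold and $f$ is an affine automorphism. A topological conjugacy between affine Anosov automorphisms of nilmanifolds is affine \cite{wal70}. Applying this on a common finite cover shows that $h$ is affine. So $h$ is a diffeomorphism, and it takes left-invariant complex structures to left-invariant ones. \qed

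\subsection{Proof of Corollary \ref{cor hodge}}
Let $f$ be a holomorphic Anosov diffeomorphism of $X$. By Theorem~\ref{thm A}, we are free to pass to finite covers and iterates. Pullback to a finite cover is injective on Dolbeault cohomology. So, by the boundedness assumption, we may assume that pullback to every further finite cover is an isomorphism on $H^{0,q}$ and $H^{1,q}$. By the Franks--Manning theorem \cite{fra70,man74}, we may also assume that $f$ is topologically conjugate to a hyperbolic automorphism of a nilmanifold $\Gamma\backslash N$.

Fix $k\ge1$, and let $p_1,\dots,p_b$ be the fixed points of $f^k$. Each lift of $f^k$ to $\wX$ has exactly one fixed point. Choose a lift $F_j$ whose fixed point lies over $p_j$. The group generated by $\Gamma$ and $F_1$ is polycyclic, and the $F_j$ are pairwise non-conjugate in it. By conjugacy separability \cite{for76}, they remain pairwise non-conjugate modulo some characteristic subgroup $\Gamma'$ of finite index in $\Gamma$.

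Let $g_j$ be the map of $X'=\Gamma'\backslash\wX$ induced by $F_j$. It has $c_j\ge1$ fixed points, and by the choice of $\Gamma'$ they all lie over $p_j$. The holomorphic Lefschetz formula \cite{ab67} gives, for $r=0,1$,
\[
\ell_r:=\sum_q(-1)^q\tr\bigl(g_j^*\,|\,H^{r,q}(X')\bigr)=c_j\,\frac{\tr\Lambda^rB_j}{\det(1-B_j)},
\]
where $B_j$ is the restriction of $Df^k$ to $T^{1,0}_{p_j}X$. Since $H^{r,q}(X')=H^{r,q}(X)$, the number $\ell_r$ does not depend on $j$. Moreover $\ell_0\ne0$. Hence $\tr B_j=\ell_1/\ell_0$ does not depend on $j$, and neither does the real trace $2\operatorname{Re}\tr B_j$. This is condition (3) of Theorem~\ref{thm A}. \qed

\subsection{Proof of Corollary \ref{cor dist}}
As above, assume that $f$ is topologically conjugate to a hyperbolic automorphism $A$ of $\Gamma\backslash N$. Let $F$ be the lift of $f$ corresponding to $A$, and let $o$ be its fixed point. The lifted foliations have global product structure, and they are holomorphic. So, as in \cite[Section~3]{zha26b}, $\wX$ is biholomorphic to $W^u(o)\times W^s(o)$, and $\Gamma$ and $F$ act factor by factor.

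By the Poincar\'e--Dulac theorem \cite[Appendix]{rr88}, we can identify $W^u(o)$ with $\CC^d$ so that $F$ acts by a polynomial automorphism $P$ whose iterates $P^k$, $k\in\ZZ$, have bounded degree. Their coefficients grow at most exponentially as $k\to+\infty$, and decay exponentially as $k\to-\infty$. Hence the least $k\geq0$ for which $P^{-k}z$ lies in the unit ball is comparable to $\log|z|$ for large $|z|$. The same holds for $A$ on the unstable subgroup $N^u$, in exponential coordinates. The conjugacy gives a homeomorphism $\Phi\colon N^u\to\CC^d$ with $\Phi A=P\Phi$. It follows that $\Phi$ and $\Phi^{-1}$ have polynomial growth.

The group $\Gamma$ acts on the space of stable leaves $N/N^s\cong N^u$ by polynomial maps of bounded degree. Its holomorphic action on $\CC^d$ is conjugate to this one by $\Phi$. By Liouville's theorem, that action is also by polynomial maps of bounded degree. The same argument applies to $W^s(o)$. So the images of the coordinates of $\wX\cong\CC^n$ under the elements $\gamma F^k$ span a finite-dimensional space $U$ of polynomials, invariant under $\Gamma$ and $F$.

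Since $\Gamma$ is nilpotent, a characteristic subgroup $\Gamma'$ of finite index acts on $U$ by triangular matrices. The finitely many diagonal characters are permuted by $A$, so they are fixed by some $A^k$ with $k\geq 1$. As $A^k-1$ is invertible on $H_1(\Gamma',\QQ)$, these characters have finite order. Thus a characteristic subgroup $\Gamma''$ of finite index acts unipotently on $U$. By Lemma~\ref{lem group}, $F$ induces an affine automorphism of the complex nilmanifold $\Gamma''\backslash\wX$. Theorem~\ref{thm A} now shows that $f$ is affine. \qed

\section{A cocycle with constant exponents that is not triangular}\label{sec example}
We close by showing that the hypothesis of Theorem~\ref{thm B} cannot be weakened to a condition on the moduli of the eigenvalues, even for holomorphic line bundles over linear maps.

\begin{example}
Let $X=\CC^2/\ZZ[i]^2$, and let $f$ be induced by a hyperbolic matrix $A\in\mathrm{SL}(2,\ZZ)$. The Hermitian form
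\[
H(z,w)=2i\,(z_1\bar w_2-z_2\bar w_1)
\]
is $A$-invariant, and its imaginary part takes even integer values on the lattice. Let $V$ be the holomorphic line bundle whose sections are the functions on $\CC^2$ satisfying
\[
u(z+\gamma)=e^{\pi H(z,\gamma)+\frac\pi2H(\gamma,\gamma)}\,u(z)\qquad(\gamma\in\ZZ[i]^2).
\]
The formula $Lu=u\circ A$ makes $V$ a holomorphic cocycle over $f$. It preserves the Hermitian metric $|u(z)|^2e^{-\pi H(z,z)}$, so all its periodic multipliers have modulus one. However, $c_1(V)$ is represented by $\operatorname{Im}H\ne0$. Hence $V$ has no nowhere vanishing continuous section, and it is not triangular.
\end{example}

\begin{remark}
The bundle $V$ is not a subquotient of the tangent cocycle, so this example does not answer Question~\ref{q moduli}. It shows that a positive answer has to use a property of $TX$ beyond its being a holomorphic cocycle.
\end{remark}

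\end{document}
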